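\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\K}{\mathsf{K}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Stable Return to Equilibrium for Finite-Range, Translation-Invariant Quantum Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

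\begin{document}
\maketitle

\begin{abstract}
For every $d\geq 3$ we construct a non-empty open set of finite-range, translation-invariant interactions on $\Z^d$ whose dynamics is mixing at infinite temperature and conserves no extensive quantity except the energy. The proof shows that an observable growing into an empty region starts a real-time avalanche that survives all small perturbations. The slow modes produced by energy conservation are controlled by a Hardy inequality.
\end{abstract}

\section*{Notation}

\begin{notation}[\textbf{Lattice geometry}]
We use the norm $|x|=\max_i|x_i|$, both on $\Z^d$ and on space-time $\Z^{d+1}$. The closed ball is $B_r(x)$, the unit vectors are $e_1,\dots,e_d$, and nearest neighbors differ by some $\pm e_i$. Writing $x=(x_\perp,x_d)$, we define the increasing family of convex cones
\[
\cK_j:=\{x\mid x_d\geq(1+2^{-j})|x_\perp|\},\qquad j\geq0 .
\]
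\end{notation}

\begin{notation}[\textbf{Observables as vectors}]
Let $\mathcal A$ be the quasi-local algebra with one-site algebra $M_D(\C)$. Let $\tr$ be its tracial state, which is the equilibrium state at infinite temperature. The completion of $\mathcal A$ for $\langle a,b\rangle=\tr(a^*b)$ is denoted by $\cH$, and $\Omega\in\cH$ is the unit. We have
\[
\cH=\bigoplus_{X\Subset\Z^d}\cH_X,
\]
where $\cH_X$ is spanned by products of traceless matrices, one at each site of $X$. In $\cH_X$ the sites of $X$ are called \emph{occupied} and the others \emph{vacant}. The space $\cH$ is also a tensor product over the sites, so operators on $\cH$ have supports. We write $\ad(a)=[a,\cdot\,]$. A vector is \emph{rapid} if its distance from the observables in $B_r(0)$ is $O(r^{-\infty})$.
\end{notation}

\begin{notation}[\textbf{Extensive observables}]
For a subgroup $\Gamma\subseteq\Z^d$, let $\cH^\Gamma$ be the Hilbert space of $\Gamma$-invariant families $\psi=(\psi_X)_{X\neq\emptyset}$, $\psi_X\in\cH_X$, with $\sum_{X\bmod\Gamma}\|\psi_X\|^2<\infty$. Thus $\cH^{\{0\}}=\cH\ominus\C\Omega$, while $\cH^{\Z^d}$ is the space of extensive observables. For a local $a$, we denote by $[a]\in\cH^\Gamma$ the sum of the $\Gamma$-translates of $a-\tr a$. Since
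\[
\|[a]\|\leq|\mathrm{supp}\,a|^{1/2}\|a\|_{\cH},
\]
this map extends to rapid vectors. We abbreviate $\langle a,\psi\rangle:=\langle[a],\psi\rangle$.
\end{notation}

\section{Introduction}

Weak Gibbs states were brought into quantum statistical mechanics as a tool for the problem of \emph{approach to equilibrium} \cite{JPT,JPS}. Pettinari \cite{Pettinari} and Wesle \cite{Wesle} have shown that equilibrium states need not be Weak Gibbs when $d\geq2$. In both examples a boundary perturbation branches through a macroscopic volume in finite imaginary time, by the mechanism of Bouch \cite{Bouch}.

These results concern the kinematics of the problem. The structural theory of \cite{JPS} also leaves two dynamical questions to be settled model by model: what happens at large times, and which quantities are conserved. In this paper we answer both near infinite temperature for an open set of interactions. The main tool is again the branching of operators in dimension larger than one, now in real time.

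Let $\Phi$ be a translation-invariant interaction of range at most $R_0$, that is, $\Phi(X)=0$ if $\mathrm{diam}\,X>R_0$. These interactions form a finite-dimensional real vector space. By the Lieb--Robinson bounds \cite{LR,NSY}, the dynamics $\tau^t$ generated by $\Phi$ preserves rapid vectors and induces a strongly continuous unitary group on every $\cH^\Gamma$. The formal Hamiltonian $H=\sum_X\Phi(X)$ defines an invariant vector of $\cH^{\Z^d}$.

\begin{defn}[\textbf{Mixing and extensive charges}]
The interaction $\Phi$ is \emph{mixing at infinite temperature} if
\[
\lim_{|t|\to\infty}\tr\big(a\,\tau^t(b)\big)=\tr(a)\tr(b),\qquad a,b\in\mathcal A .
\]
An \emph{extensive charge} of $\Phi$ is a $\tau$-invariant vector of $\cH^{\Z^d}$.
\end{defn}

Mixing implies return to equilibrium in the sense of Robinson \cite{Robinson}: $\omega\circ\tau^t\to\tr$ for every state $\omega$ normal with respect to the trace. Extensive, or pseudolocal, charges are the conserved quantities relevant for hydrodynamics \cite{Prosen,Doyon,AD}. No rate of decay is imposed on them.

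A typical interaction is expected to be mixing and to have the energy as its only charge. Relaxation has been proved for solvable models, such as free fermions, the XY chain and Ising models of infinite range \cite{LanfordRobinson,ArakiBarouch,Radin}. All of these have infinitely many charges. It is also known for certain circuits, which do not conserve an energy \cite{BKP}. For many non-integrable models, strictly local charges have been excluded \cite{Shiraishi,ShiraishiTasaki}, but the exclusion of quasi-local ones is described as an important unsolved problem in \cite{Ampelogiannis}. Our main result gives both properties, and shows that they are stable.

\begin{thm}[\textbf{Stable return to equilibrium}]\label{thm:main}
Let $d\geq3$ and $R_0\geq8$. There exist $D\in\mathbb N$ and a non-empty open set $\mathcal U$ of translation-invariant interactions of range at most $R_0$ such that, for every $\Phi\in\mathcal U$:
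\begin{enumerate}
\item[(i)] $\tau^t$ has purely absolutely continuous spectrum on $\cH\ominus\C\Omega$;
\item[(ii)] $\tau^t$ has purely absolutely continuous spectrum on $\cH^{\Z^d}\ominus\C H$.
\end{enumerate}
In particular, $\Phi$ is mixing at infinite temperature, and its extensive charges are the multiples of $H$.
\end{thm}

Part (ii) has a consequence for translation-invariant initial states, which are the subject of \cite{JPT,JPS}. For such a state $\omega$, let $\sigma(\omega):=\log D-s(\omega)$, where $s$ is the specific entropy. Let $\omega_+$ be any limit point of $T^{-1}\int_0^T\omega\circ\tau^t\,dt$ as $T\to\infty$. For small $\sigma(\omega)$, let $\omega_{\rm eq}$ be the thermal equilibrium state with the same specific energy as $\omega$.

\begin{cor}[\textbf{Approach to equilibrium to leading order}]\label{cor:approach}
For $\Phi\in\mathcal U$ and every local $a$,
\[
\omega_+(a)-\omega_{\rm eq}(a)=o\big(\sqrt{\sigma(\omega)}\,\big)\qquad\text{as }\sigma(\omega)\to0,
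\]
uniformly in $\omega$ and $\omega_+$.
\end{cor}

For comparison, the initial discrepancy $\omega(a)-\omega_{\rm eq}(a)$ can be of order $\sqrt{\sigma(\omega)}$.

The proof borrows several ideas. The unperturbed model imitates operator spreading in random circuits \cite{NVH}. Coherent errors are expanded in fault paths, as in quantum fault tolerance \cite{TB,AGP}, and are sorted by a hierarchy of boxes in the manner of G\'acs \cite{Gacs}. The resulting growth problem resembles first passage percolation in a hostile environment \cite{SS}. Comparing the two directions of time is an idea familiar from Hopf's argument \cite{Hopf} and from the derivation of the KMS condition in \cite{HKTP}.

In Section \ref{sec:proof} we prove Theorem \ref{thm:main} and Corollary \ref{cor:approach}, and we describe the limits of the method.

\section{Proof of the theorem}\label{sec:proof}

Besides Lieb--Robinson bounds, we use two published results.

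\begin{rem}[\textbf{External input}]\label{rem:input}
\emph{Lin's theorem} \cite{Lin}: if $Z_N$ are matrices of any size with $\|Z_N\|\leq1$ and $\|[Z_N,Z_N^*]\|\to0$, there are normal matrices $\hat Z_N$ with $\|\hat Z_N-Z_N\|\to0$.

\emph{Quantum expanders} \cite{Hastings,Pisier}: there is an absolute constant $n$ such that in every dimension one can find unitaries $u_1,\dots,u_n$ with $\|\sum_ju_jau_j^*\|_2\leq\frac n2\|a\|_2$ for all traceless $a$.
\end{rem}

The argument has three steps. First, an observable that lights up a site deep inside a vacant cone keeps growing forever, up to a small localized error. This produces vectors with absolutely continuous spectral measure. Second, orthogonality to these vectors forces a vector $\psi$ of the singular subspace to look like a function of the energy wherever it borders a vacant cone. Third, the error in this statement vanishes exactly on $\Omega$ and $H$. A Hardy inequality then lets us absorb it.

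Below, $C,c>0$ depend only on $d$ and $R_0$. The parameters are chosen in the following order: a small $\mu>0$; then $\varepsilon:=\mu^2$ and $J:=\lceil\mu^{-1/2}\rceil$; a power of two $q\geq\max(2^J,1/\varepsilon)$; a large integer $N$; and finally a small neighborhood $\mathcal U$ of the interaction $\Phi_0$ defined next.

\subsection{Construction of the interaction}

\paragraph{Clocks.}
Each site contains a spin with Hilbert space $\C^N$, called its \emph{clock}. We set
\[
h:=\tfrac{2\pi}3S^z,\qquad Z:=\tfrac2NS^-,\qquad\text{so that}\quad e^{-\ii th}Ze^{\ii th}=e^{2\pi\ii t/3}Z .
\]
By Lin's theorem there is a normal $\hat Z$ with $\|\hat Z-Z\|\to0$ as $N\to\infty$. By the classical limit of the moments of a spin, its eigenvalue distribution tends to the projection of the uniform measure on the sphere onto the equatorial disc. This law is rotation invariant and gives mass at most $\varepsilon^2$ to $\{|\zeta|<\varepsilon\}$.

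We write $\zeta=|\zeta|e^{2\pi\ii\theta/3}$ and call $\theta\in\mathbb R/3\Z$ the \emph{phase}. We round the phases of $\hat Z$ to a grid whose mesh tends to zero slowly enough. We may then assume that $\hat Z$ is invertible and that, among its eigenvalues with any given phase, a fraction at most $2\varepsilon^2$ has modulus below $\varepsilon$.

Fix a continuous $\chi:[0,\infty)\to[0,1]$ that vanishes near $0$ and equals $1$ on $[\varepsilon,\infty)$. At the site $z$, we denote by $\theta_z$ the phase of $\hat Z$ and put $\chi_z:=\chi(|\hat Z|)$. These operators commute.

\paragraph{Registers.}
Each site also contains a \emph{core}, several \emph{buffers} and several \emph{mailboxes}, all copies of $\C^q$. Buffers and mailboxes are grouped into disjoint \emph{lines}.
\begin{itemize}
\item For each ordered pair $(z,z')$ of nearest neighbors there are two lines, numbered $1$ and $2$. Each consists of a buffer at $z$, a mailbox at $z$ and a buffer at $z'$.
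\item At each site there are \emph{probe lines} labelled by $(i,\alpha)$, where $1\leq i\leq d$, $1\leq\alpha\leq m$, and $m$ is the absolute constant of Lemma \ref{lem:W}. Each consists of a buffer and a mailbox.
\end{itemize}
Finally, a site contains $15$ \emph{seeds} and one \emph{key}. A seed has an orthonormal basis labelled by the Clifford unitaries, modulo phases, acting on the core and all buffers of the site. The key is specified in Lemma \ref{lem:W}.

\paragraph{The schedule.}
Divide $\mathbb R/3\Z$ into $15$ cycles of length $1/5$, and each cycle into $8$ slots of length $1/40$. The even slots are idle. In the odd slots of cycle $k$, a site performs the following gates, in this order.
\begin{enumerate}
\item \emph{Scramble}: apply to the core and the buffers the Clifford unitary stored in seed $k$.
\item \emph{Write}: on each outgoing line and each probe line, swap the site's buffer with the mailbox.
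\item \emph{First read}: on each incoming line numbered $1$, swap the site's buffer with the mailbox.
\item \emph{Second read}: do the same on the incoming lines numbered $2$.
\end{enumerate}
We write each scramble and each swap as $e^{\ii G}$ with $\|G\|\leq\pi$. We multiply $G$ by a fixed continuous non-negative pulse of integral one supported in its slot. The sum of these terms for the site $z$ is a continuous function $F_z(\theta)$ with $\|F_z(\theta)\|\leq C$.

\paragraph{Exchange operators.}
For two sites, let $P$ be the orthogonal projection, in their Hilbert--Schmidt space, onto the functions of $h\otimes1+1\otimes h$. On the pair $\{x,x+e_i\}$ we call it $P_{x,i}$.

\begin{lem}\label{lem:W}
There are an absolute constant $m$ and self-adjoint contractions $W^1,\dots,W^m$ on two sites, commuting with $h\otimes1+1\otimes h$, such that
\begin{equation}\label{eq:gap}
\sum_\alpha(\ad W^\alpha)^2\geq c\,(1-P).
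\end{equation}
Moreover, if $N$ is large and $\xi=a\otimes1+1\otimes b$ with $a,b$ traceless, then
\begin{equation}\label{eq:linear}
\dist\big(\xi,\C(h\otimes1+1\otimes h)\big)\leq C\|(1-P)\xi\|.
\end{equation}
\end{lem}

\begin{proof}
On each eigenspace of $h\otimes1+1\otimes h$ in $\C^N\otimes\C^N$, choose a finite irreducible unitary group containing $-1$. The commutant of the product of these groups consists of the functions of $h\otimes1+1\otimes h$. Let the key have a basis labelled by the elements $g$ of the product, and put $u_0:=\sum_g|g\rangle\langle g|\otimes g$, using the key of the first site. Let $u_1,\dots,u_n$ be an expander on all factors of the two sites other than the clocks.

Let $\xi_0$ be the component of a vector $\xi$ that is trivial outside the clocks. Then
\[
\sum_{j\geq1}\|[u_j,\xi]\|\geq\tfrac n2\|\xi-\xi_0\|,\qquad\|[u_0,\xi_0]\|^2=2\|(1-P)\xi_0\|^2 .
\]
Hence the real and imaginary parts of $u_0,\dots,u_n$ satisfy \eqref{eq:gap}.

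For \eqref{eq:linear}, let $\xi_1,\xi_2$ be independent and uniform on the spectrum of $h$. Consider the positive operator $f\mapsto\mathbb E[\,\mathbb E[f(\xi_1)\mid\xi_1+\xi_2]\mid\xi_1]$. It commutes with the reflection $\xi_1\to-\xi_1$ and has trace $(2N-1)/N$. The trace of its product with the reflection is a Riemann sum converging to
\[
2\int_0^{1/2}\frac{1-2u}{1-u}\,du=2-2\ln2 .
\]
Its traces on even and odd functions therefore tend to $2-\ln2$ and $\ln2$. Constants have eigenvalue $1$ and linear functions have eigenvalue $1/2$. Since $1-\ln 2<1/3$ and $\ln2-1/2<1/3$, all other eigenvalues are below $1/3$ for large $N$.

Thus $\|P(a\otimes1)\|^2\leq\|a\|^2/3$ for $a\perp1,h$, and $\|P\xi\|^2\leq\frac23\|\xi\|^2$ if $a,b\perp1,h$. Finally, $P$ fixes $h\otimes1+1\otimes h$ and annihilates $h\otimes1-1\otimes h$.
\end{proof}

\paragraph{Probes.}
The normalized Fej\'er kernel
\[
f(s):=\Big(\frac{\sin(\pi Js/3)}{J\sin(\pi s/3)}\Big)^2
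\]
has non-negative Fourier coefficients. Hence $f(\theta-\theta')=\xi(\theta)\cdot\xi(\theta')$ for a continuous unit vector $\xi(\theta)\in\mathbb R^{2J-1}$. Take anticommuting Pauli strings $\gamma_j$ on $\C^q$ and put $\gamma(\theta):=\sum_j\xi_j(\theta)\gamma_j$. This is a traceless self-adjoint unitary, and $\tr(\gamma(\theta)\gamma(\theta'))=f(\theta-\theta')$. Let $\gamma_y^{i,\alpha}$ be its copy on the mailbox of the probe line $(i,\alpha)$ at $y$.

The interaction $\Phi_0$, of range $8$, is defined by
\begin{equation}\label{eq:H}
H_0:=\sum_zh_z+\sum_z\chi_zF_z(\theta_z)+\mu\sum_{\substack{x,i,\alpha\\ y=x+8e_d}}W^\alpha_{x,x+e_i}\,\chi_y\,\gamma^{i,\alpha}_y(\theta_y).
\end{equation}

\paragraph{A normal form.}
It is convenient to make the conserved energy exactly on-site. Put $\hat h:=h/\|h\|_\cH$, $\mathbf h:=\sum_z\hat h_z$ and $\cL_0:=\sum_z\ad h_z$.

\begin{lem}\label{lem:normal}
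Let $N$ be large and $\Phi$ close enough to $\Phi_0$. There is a finite-depth unitary circuit $\cT$ on $\cH$, periodic under a finite-index subgroup $\Gamma_0$, such that $\cT\Omega=\Omega$, $\cT\mathbf h\in\C H$ and
\[
\cT^{-1}\tau^t\cT=e^{\ii t\cL_0}U(t),\qquad \frac{dU}{dt}=\ii\Big(\cL^{\rm id}(t)+\sum_xV_x(t)\Big)U .
\]
Here $\cL^{\rm id}(t):=\sum_z\ad\big(\chi_zF_z(\theta_z+t)\big)$ is the \emph{ideal} generator, and, with $y=x+8e_d$,
\[
V_x(t)=\mu\sum_{i,\alpha}\ad\Big(W^\alpha_{x,x+e_i}\,\chi_y\,\gamma_y^{i,\alpha}(\theta_y+t)\Big)+\mathcal R_x(t).
\]
The remainder $\mathcal R_x(t)$ is self-adjoint, is supported in $B_C(x)$, annihilates $\Omega$, and has norm at most $\mu^2$.
\end{lem}

\begin{proof}
The last two sums in \eqref{eq:H} consist of continuous functions of $\hat Z$ that do not depend on $N$, multiplied in the last sum by a contraction commuting with $\sum_z h_z$. Approximate these functions by polynomials in $\hat Z,\hat Z^*$, and replace $\hat Z$ by $Z$. As $N\to\infty$, this shows two things. Conjugating a term by $e^{-\ii t\sum h_z}$ replaces $\theta$ by $\theta+t$, up to $o(1)$ uniformly in $t$. Its commutator with $\sum_z h_z$ has norm $o(N)$.

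Let $\mathfrak e_x$ be the sum of the components of $H$ in those $\cH_X$ whose lexicographically first point is $x$. Write
\[
\mathfrak e_x=\|\mathfrak e_x\|(\cos\vartheta\,\hat h_x+\sin\vartheta\,v_x)
\]
with a unit vector $v_x\perp\hat h_x$. Then $\|\mathfrak e_x\|\geq cN$ and $\vartheta=O(1/N)$. Let $u_x$ act on the tensor factor of $B_{R_0}(x)$ as the rotation by $\vartheta$ in the plane of $\hat h_x$ and $v_x$, and as the identity on its orthogonal complement.

For $x'\neq x$, the gate $u_x$ fixes $\hat h_{x'}$ and $v_{x'}$. Indeed, each of their components either is vacant at $x$, or lies inside $B_{R_0}(x)$ and has a different first point. Let $\cT$ be the product of all $u_x$, arranged periodically in $C$ layers of widely separated gates. Then $\cT\mathbf h\in\C H$.

Conjugation by one layer adds $\sum_x(u_x^{-1}\ad(H)u_x-\ad(H))$ to the generator. Each summand is local, annihilates $\Omega$, and has norm at most
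\[
C\vartheta+C\|\cL_0\mathfrak e_x\|/N=o(1)+C\|\Phi-\Phi_0\|.
\]
Passing to the interaction picture with respect to $\cL_0$ gives the claim.
\end{proof}

The generator of $U$ has range and local norms bounded by $C$, so its Lieb--Robinson constants are independent of $\mu$, $q$ and $N$. The factor $e^{\ii t\cL_0}$ preserves each $\cH_X$.

The ideal dynamics has a strict light cone. In a time interval of length $1/40$, at most one pulse is active for each value of a clock. On such an interval the terms attached to distinct scrambles and lines commute, so the propagator is a product of commuting local gates. We fix $R\leq C$ such that an operator at $x$, or a term $V_x$, stays supported in $B_{R/2}(x)$ under the ideal dynamics for one unit of time.

\subsection{Histories and faults}

In this subsection and the next we work in a large finite box. All estimates are uniform in the box and pass to infinite volume by the Lieb--Robinson bounds.

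Let $E_z$ be the projection onto observables that are trivial on the core and the seeds of $z$, and are functions of $\theta_z$ on its clock. At an integer time $t$ a scramble may be in progress. We define $E_z(t)$ by undoing its completed part, computed with $\chi_z=1$, then applying $E_z$, and then redoing that part. No other ideal gate touches the core or the buffers during a scramble. Hence, when $\chi_z=1$, this definition amounts to treating every scramble as instantaneous, at the end of its slot.

For each site $z$ and integer $t\geq0$ we introduce variables with values in $\{0,1\}$, and associate an operation with each:
\begin{itemize}
\item $\mathsf v(z,t)$: project at time $t$ onto the vectors vacant at $z$. We call $z$ \emph{vacant} if $\mathsf v=1$ and \emph{occupied} otherwise.
\item $\mathsf d(z,t)$: apply $E_z(t)$. We call $z$ \emph{dormant} if $\mathsf d=1$ and \emph{lit} otherwise.
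\item $\mathsf o(z,t)$, for $t\geq1$: switch off $V_z$ during $(t-1,t)$. We call $z$ \emph{struck} if $\mathsf o=0$.
\end{itemize}
A \emph{history} is an assignment of these variables. For a monomial $\mathsf m$ involving times up to $t$, let $U_{\mathsf m}(t)$ be the evolution modified by the corresponding operations. We put
\[
\K(\mathsf m):=U(t)^{-1}U_{\mathsf m}(t).
\]
This contraction does not depend on the choice of $t$. Every function of finitely many variables is a multilinear polynomial, and we extend $\K$ linearly.

Given a vector $\varphi$, we call a history up to a fixed final time \emph{admissible} if $\K$ of its indicator does not annihilate $\varphi$. If $F$ vanishes on all admissible histories, then $\K(F)\varphi=0$. A \emph{chain} is a sequence of sites with steps of length at most $R$.

\begin{lem}\label{lem:causal}
In an admissible history every lit site is occupied. Every site occupied at time $t\geq1$ is joined to a site occupied at time $t-1$ by a chain whose interior points are struck at time $t$.
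\end{lem}

\begin{proof}
The first claim holds because $E_z(t)$ fixes the vectors vacant at $z$.

For the second, let $Y$ consist of the given site $z$ and all struck sites joined to it by a chain of struck sites. Suppose that the $R$-neighborhood of $Y$ is vacant at time $t-1$. The step from $t-1$ to $t$ is a signed sum of propagators in which $V_x$ is switched on only at struck sites. Pass to the interaction picture with respect to the ideal dynamics. The terms with $x\in Y$ annihilate the vectors vacant on the $R/2$-neighborhood of $Y$, and the other terms do not touch this neighborhood. It therefore remains vacant, and the final ideal evolution leaves $z$ vacant.
\end{proof}

Put $\Lambda:=1000d$. We say that $(z,t)$, $t\geq1$, is a \emph{fault} if one of the following holds.
\begin{enumerate}
\item[(F1)] The site $z$ is struck at time $t$.
\item[(F2)] The site $z$ is dormant at $t-1$ and lit at $t$, and some nearest neighbor $z'$ is dormant at $t-1$, $t$ and $t+1$.
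\item[(F3)] With $t_0=\max(t-\Lambda-1,0)$, all sites of $B_1(z)$ are vacant at $t_0$ and dormant at $t_0,\dots,t$, and $z$ is occupied at $t$.
\end{enumerate}
Let $\mathsf f_p$ be the indicator of a fault at the space-time point $p$.

\begin{lem}\label{lem:fault}
There is $\delta\leq C\mu^c$ such that, for every finite set $S$ and every monomial $\mathsf m$,
\[
\Big\|\K\Big(\mathsf m\prod_{p\in S}\mathsf f_p\Big)\Big\|\leq\delta^{|S|}.
\]
\end{lem}

\begin{proof}
\emph{Expansion at one site.} Consider a stretch of one or two unit steps that starts with $E_z(t)$. Suppose that during this stretch the clock, core, buffers and seeds of $z$ are acted upon only by the ideal generator, and possibly by $1-E_z(t+1)$. We expand the evolution as follows, stopping at the first \emph{error}.

At the start of each step the clock factor is a function of $\theta_z$. Let $\mathsf R_z$ be left and right multiplication by the spectral projection of $\hat Z$ on $\{|\zeta|\geq\varepsilon\}$. On the range of $\mathsf R_z$ we may set $\chi_z=1$. So the propagator equals the one with $\chi_z=1$, plus a difference of two propagators preceded by $1-\mathsf R_z$. The last factor is an error. Its norm on functions of $\theta_z$ is at most $2\varepsilon$.

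After each scramble we insert $1=O_z+(1-O_z)$. Here $O_z$ projects onto the Pauli strings on the core and buffers that are either trivial, or non-trivial on every one of these registers. A stretch uses each seed at most once, so the seed is trivial when it is used. The squared norm after the scramble is then an average over the Clifford group, which is transitive on non-trivial strings up to signs. Hence the scramble followed by $1-O_z$ has norm at most $C/q\leq C\varepsilon$ on such vectors. This is the second kind of error.

The expansion has at most $C$ terms. In the term without errors, which we call \emph{regular}, a scramble with trivial input does nothing. A scramble with non-trivial input makes the core and all buffers non-trivial, and so does every later scramble in the stretch. In particular:
\begin{equation}\label{eq:dormant}
\parbox{0.82\textwidth}{if a regular step begins and ends with $z$ dormant, each scramble of $z$ in it acts as the projection $I_z$ onto the observables trivial on its core and buffers.}
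\end{equation}

\emph{One event.} Suppose that no $V_x$ acts near an event (F2) or (F3). We claim that the term in which all its sites are regular vanishes.

In (F2), the core of $z$ is non-trivial at time $t$. After a scramble ending by $t+1/5$, so are all its buffers. The write slot of $z$ overlaps at most one of the two read slots of $z'$. On the other line from $z$ to $z'$, the write and the next read are exact swaps. They carry a non-trivial operator to a buffer of $z'$ by time $t+3/5$. The next scramble makes the core of $z'$ non-trivial, and $E_{z'}(t+1)$ gives zero.

In (F3), all lines at $z$ are trivial at time $t_0$. By \eqref{eq:dormant} they stay trivial. The gates of $z$ then do nothing, whatever its phase, and $z$ stays vacant.

Both arguments allow arbitrary operations on the other sites.

\emph{Many faults.} Choose $S'\subseteq S$ with $|S'|\geq c|S|$ such that all times in $S'$ are congruent modulo $\Lambda+4$, and points with equal times are more than $10R$ apart. We expand the factors with $p\notin S'$ in monomials.

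For $p=(z,t)\in S'$, let $\mathsf o_p$ be the product of the variables $\mathsf o$ over $B_R(z)$ and the steps in $[t-\Lambda-1,t+1]$. Then $\mathsf f_p(1-\mathsf o_p)$ is a signed sum of at most $C$ monomial multiples of a single factor $1-\mathsf o$. Likewise, $\mathsf f_p\mathsf o_p$ is a signed sum of at most $C$ monomial multiples of $\mathsf o_p$ times a single event (F2) or (F3). This gives at most $C^{|S|}$ terms in total.

In each term, the factors $1-\mathsf o$ produce a mixed difference in the coupling constants of the corresponding $V_x$. By Duhamel's formula, this is an average of products of unitary propagators with one insertion of each of these $V_x$. Each insertion has norm at most $C\mu$ and is far from the selected events.

At the sites of the selected events we use the one-site expansion. A non-zero term contains an error for every event. The bounds on these errors multiply. Indeed, at the start of a step we may insert, at each site still being expanded, the projection onto functions of the phase with trivial upcoming seeds. The phases of these sites are conserved during the step. For fixed phases, the step is an ordered product of contractions, insertions and errors.

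The total is at most $C^{|S|}(C\mu)^{|S'|}$.
\end{proof}

\subsection{Survival of the avalanche}

Let $M$ be a large power of two, depending only on $d$ and $R$. Put $N_0:=3^{d+1}$ and
\[
\kappa_n:=2^nM,\qquad M_n:=\kappa_n^{4N_0+6},\qquad L_0:=M_0,\qquad L_{n+1}:=M_nL_n .
\]
Then $L_{n+1}$ divides $L_n^2$, and $\log L_n\leq C(n+1)^2$. We tile space-time by \emph{$n$-boxes} of side $L_n$. A $0$-box is \emph{bad} if it contains a fault. An $(n+1)$-box is \emph{bad} if it contains at least two bad $n$-boxes.

Let $\mathcal Q_n:=[-L_n^{20},L_n^{20})^{d+1}$. For $n\geq n_0$, let $G_n$ be the indicator that $\mathcal Q_k$ contains no bad $k$-box for any $n_0\leq k\leq n$. Put $G_{n_0-1}:=1$.

\begin{lem}\label{lem:G}
If $\mu$ is small, then $\|\K(\mathsf m(G_{n-1}-G_n))\|\leq\mu^{c2^n}$ for all $n\geq n_0$ and all monomials $\mathsf m$. The constant $c$ does not depend on $n_0$.
\end{lem}

\begin{proof}
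For $F=\sum_SF_S\prod_{p\in S}\mathsf f_p$, set $|F|:=\sum_S|F_S|\delta^{|S|}$. This bounds $\|\K(\mathsf mF)\|$, and it is multiplicative for functions of disjoint sets of faults. Let $\beta_n$ be the largest norm of the indicator of a bad $n$-box. Then $\beta_0\leq C\delta$.

The indicator that at least two events of a family occur is $\sum_{k\geq2}(-1)^k(k-1)\mathrm e_k$, where $\mathrm e_k$ is the $k$-th elementary symmetric polynomial in their indicators. Hence $\beta_{n+1}\leq(M_n^{d+1}\beta_n)^2$ as long as the bracket is at most one. Since $\sum_n2^{-n}\log M_n<\infty$, we get $\beta_n\leq(C\delta)^{2^n}$.

A bad $k$-box contains a bad $(k-1)$-box. Therefore $G_n$ is a product over disjoint boxes, namely the $n_0$-boxes of $\mathcal Q_{n_0}$ and the $k$-boxes of $\mathcal Q_k\setminus\mathcal Q_{k-1}$. There are at most $C^{2^k}$ of them at level $k$. Thus $|G_{n-1}-G_n|\leq(C\delta)^{2^n}$.
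\end{proof}

We fix $n_0$ with $c2^{n_0}\geq8$, and then a large integer $\ell\geq100L_{n_0}$. Both depend only on $d$ and $R_0$. Let $A$ be the indicator that some site of $B_1(\ell e_d)$ is lit at one of the times $1,\dots,2\ell$. Note that $1-A$ is a monomial. Put $y:=6e_d$.

\begin{prop}[\textbf{Escaping vectors}]\label{prop:escape}
Let $\varphi$ be a local vector vacant on $\cK_0\setminus\{y\}$. Then
\[
\varphi^{\rm esc}:=\lim_{n\to\infty}\K(AG_n)\varphi
\]
is rapid and orthogonal to $\Omega$. For $\Gamma\in\{\{0\},\Gamma_0\}$, the vector $[\varphi^{\rm esc}]$ lies in the absolutely continuous subspace of $\cT^{-1}\tau^t\cT$ in $\cH^\Gamma$.
\end{prop}

The difficulty is that (F2) concerns only sites that have just been lit. A site lit long ago through a fault may block the avalanche, and such sites may accumulate slowly. We need a deterministic lemma showing that they are overtaken.

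Fix an admissible history, and declare all points at or beyond its final time to be faults. Let $\Sigma$ be the complement of $\cK_0\setminus\{y\}$, together with the complement of our finite box. A site is \emph{reached} at time $t$ if it is occupied, or if it is struck and joined by a chain of struck sites to a site occupied at time $t-1$.

Let $T(z)$ be the first time at which $z$ is reached, with $T:=0$ on $\Sigma$. Outside $\Sigma$ we have $T\geq1$. By Lemma \ref{lem:causal},
\begin{equation}\label{eq:ancestor}
\text{if $T(z)<\infty$, then $z$ is joined to $\Sigma$ by a chain on which $T\leq T(z)$.}
\end{equation}
Let $\Sigma_n$ consist of $\Sigma$ and of all $z$ such that $(z,T(z))$ is within distance $L_n$ of a bad $n$-box. With $\Lambda_n:=\Lambda(1+2^{-n})/2$, define
\[
T^*(x):=\min_z\big(T(z)+\Lambda|x-z|\big),\qquad T_n(x):=\min_{z\in\Sigma_n}\big(T(z)+\Lambda_n|x-z|\big).
\]
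We put $g_n:=T_n-T^*$. A site attaining the first minimum is a \emph{leader} of $x$. The function $T^*$ is $\Lambda$-Lipschitz and $g_n$ is $2\Lambda$-Lipschitz.

\begin{lem}\label{lem:front}
There are numbers $c_n\leq4d$ such that, if $g_n(x)\geq4\Lambda L_n$ and $|x'-x|\leq L_n$, then
\[
T^*(x')\leq T^*(x)+c_nL_n .
\]
\end{lem}

\begin{proof}
\emph{The case $n=0$.} Suppose $g_0(x)>\Lambda$, and let $z$ be a leader of $x$. Then $z\notin\Sigma_0$ and $\dist(z,\Sigma)\geq2$. There is no fault within distance $L_0$ of $(z,T(z))$, so $z$ is occupied at time $T(z)$.

Since $z$ is a leader, $T\geq T(z)-\Lambda$ on $B_1(z)$. As (F3) fails, some site of $B_1(z)$ is lit by time $T(z)$. As (F2) fails, all sites of $B_1(z)$ have been lit by time $T(z)+2d$. Hence $T^*(x+u)\leq T^*(x)+2d$ for $|u|\leq1$. Repeating this at most $L_0$ times gives $c_0=2d$.

\emph{Locating the obstructions.} Assume the statement for $n$, and write $\kappa=\kappa_n$. We claim that if
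\[
g_{n+1}(x)\geq2\Lambda L_{n+1}\qquad\text{and}\qquad g_n(x)<4\Lambda L_n,
\]
then $(x,T^*(x))$ is within distance $3\Lambda\kappa^{4N_0+3}L_n$ of a bad $n$-box whose $(n+1)$-box is not bad.

Let $z\in\Sigma_n$ minimize $T(z)+\Lambda_{n+1}|x-z|$. Then
\begin{equation}\label{eq:z}
T(z)+\Lambda_{n+1}|x-z|<T^*(x)+4\Lambda L_n .
\end{equation}
The bound on $g_{n+1}$ gives $z\notin\Sigma_{n+1}$ and $\dist(z,\Sigma)>L_{n+1}$. So at most $N_0$ bad $n$-boxes lie within distance $L_{n+1}$ of $(z,T(z))$.

The $L_n$-neighborhood of each of these boxes meets at most two of the shells of radii $(\rho/\kappa,\kappa\rho]$ around $(z,T(z))$, where $\rho=\kappa^{2i+1}L_n$ and $1\leq i\leq2N_0+1$. We choose $\rho$ so that its shell contains no point $(z',T(z'))$ with $z'\in\Sigma_n$. Then
\begin{equation}\label{eq:shell}
T_n(x')\geq T(z)+100d\rho\qquad\text{if }\rho\leq|x'-z|\leq2\rho .
\end{equation}
To see this, bound $T(z')+\Lambda_n|x'-z'|-T(z)$ from below for $z'\in\Sigma_n$. By minimality, $T(z')\geq T(z)-\Lambda_{n+1}|z'-z|$. There are three cases.
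\begin{itemize}
\item If $(z',T(z'))$ is within distance $\rho/\kappa$ of $(z,T(z))$, a lower bound is $500d\rho(1-1/\kappa)-\rho/\kappa$.
\item If $|z'-z|\geq\kappa\rho/\Lambda$, a lower bound is $(\Lambda_n-\Lambda_{n+1})\kappa\rho/\Lambda-2\Lambda\rho=(M/4-2\Lambda)\rho$.
\item Otherwise $|T(z')-T(z)|>\kappa\rho$, and minimality forces $T(z')-T(z)>\kappa\rho$.
\end{itemize}
This proves \eqref{eq:shell}.

Suppose now that $|x-z|>\rho$. By \eqref{eq:ancestor} there is a site $z_1$ with $\rho\leq|z_1-z|\leq\rho+R$ and $T(z_1)\leq T(z)$. Fix a geodesic from $z$ to $x$. We walk from $z_1$ along the sphere of radius $\rho$ around $z$ until we meet the geodesic, using at most $8\rho/L_n$ steps of length at most $L_n$. Step by step, \eqref{eq:shell} shows that the induction hypothesis applies, and $T^*\leq T(z)+32d\rho$ along this walk.

We continue along the geodesic. At distance $u\geq\rho$ from $z$, minimality gives $T_n\geq T(z)+500du$. The induction hypothesis therefore keeps applying, and it gives $T^*\leq T(z)+40du$. At $x$ this contradicts \eqref{eq:z}.

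Hence $|x-z|\leq\rho$. By \eqref{eq:z} and the definition of $T^*$, also $|T^*(x)-T(z)|\leq\Lambda\rho$. Since $z\in\Sigma_n\setminus\Sigma_{n+1}$, the claim follows.

\emph{The inductive step.} Let $g_{n+1}(x)\geq4\Lambda L_{n+1}$. We go from $x$ to $x'$ along a geodesic, in at most $M_n$ steps of length $L_n$, the last one possibly shorter. On the way $g_{n+1}\geq2\Lambda L_{n+1}$. The graph of $T^*$ passes near at most $C$ boxes of level $n+1$, and each one that is not bad contains at most one bad $n$-box.

By the claim, the induction hypothesis applies to all but $C\kappa^{4N_0+3}$ steps. Each exceptional step increases $T^*$ by at most $\Lambda L_n$. We may thus take $c_{n+1}=c_n+C/\kappa_n$, with $C$ independent of $M$. For large $M$ all $c_n$ are at most $4d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:escape}]
Let $t$ be a large integer, let $\bar n$ be minimal with $L_{\bar n}^{20}\geq t^3$, and put $L:=L_{\bar n}\leq t^{3/10}$. We first show that an admissible history with $AG_{\bar n}=1$ has, at time $t$, an occupied site in each of the half-spaces $\{\pm z_1\geq t/(30d)\}$.

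\emph{The front advances.} Let $p_s:=se_d\pm\lfloor(s-\ell)/4\rfloor e_1$ for $\ell\leq s\leq t^2$. Then $\dist(p_s,\Sigma)\geq s/6$. Let $n(s)\geq n_0$ be minimal with $L_{n(s)}^{20}\geq100ds$. Since $\ell$ is large, $L_{n(s)}\leq s/100$. For $n(s)\leq n\leq\bar n$ the cube $\mathcal Q_n$ contains no bad $n$-box, so
\[
T_n(p_s)\geq80ds .
\]
Since $A=1$, we have $T^*(p_\ell)\leq2\ell+\Lambda\leq4d\ell$. Applying Lemma \ref{lem:front} repeatedly, with steps $L_{n(s)}$, we obtain $T^*(p_s)\leq5ds$ for all $s\leq t^2$.

\emph{The front has bounded speed.} A chain of simultaneous faults of diameter at least $L_n$ meets a bad $n$-box. This follows by induction. A chain of diameter at least $L_{n+1}$ contains $M_n/5$ well separated subchains of diameter at least $L_n$, lying in at most $4^{d+1}$ boxes of level $n+1$. One of these boxes is therefore bad.

Inside $\mathcal Q_{\bar n}$, every reached site is thus within distance $2L$ of a site occupied one step earlier. In particular $T^*(p_{t^2})>2t$, since otherwise $p_{t^2}$ would be within distance $5Lt$ of $\Sigma$.

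\emph{The front is present at time $t$.} Let $s$ be the first index with $T^*(p_s)>t+\Lambda L$. Then $s\geq t/(5d)$, and $g_{\bar n}\geq4\Lambda L$ on $B_L(p_s)$. A leader $z$ of $p_s$ satisfies $|z-p_s|<L$. Otherwise $T^*$ would increase by $\Lambda L$ over the last $L$ steps of a geodesic from $z$ to $p_s$, contrary to Lemma \ref{lem:front}.

Hence $t<T(z)\leq t+2\Lambda L$. Going back in time, we find a site occupied at time $t$ within distance $CL^2=o(t)$ of $p_s$. It lies in the required half-space.

\emph{From histories to vectors.} Let $\mathsf m^\pm$ be the monomial stating that the half-space is vacant at time $t$. We have shown that $\K(\mathsf m^\pm AG_{\bar n})\varphi=0$. Let $n$ be maximal with $L_n^{20}+2<t$, so that $AG_n$ involves only times before $t$. The component of $U(t)\K(AG_n)\varphi$ that is vacant on the half-space has norm
\[
\|\K(\mathsf m^\pm AG_n)\varphi\|=\|\K(\mathsf m^\pm A(G_n-G_{\bar n}))\varphi\|\leq C\mu^{c2^n}\|\varphi\|.
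\]
The same bound holds for $\|\varphi^{\rm esc}-\K(AG_n)\varphi\|$. It is $O(t^{-\infty})$, because $\log t\leq C(n+2)^2$. Therefore
\begin{equation}\label{eq:escape}
\sum_{X:\ \mathrm{diam}X<t/(15d)}\big\|(U(t)\varphi^{\rm esc})_X\big\|^2=O(t^{-\infty}),
\end{equation}
where $X=\emptyset$ is included. In particular $\varphi^{\rm esc}\perp\Omega$.

Next we check locality. The function $A(G_{n-1}-G_n)$ involves at most $CL_n^{20(d+1)}$ variables, so the sum of the moduli of its coefficients is at most exponential in this number. For a monomial, $\K$ is a product of evolved local projections and of cocycles generated by evolved terms $V_x$. By the Lieb--Robinson bounds,
\begin{equation}\label{eq:local}
\parbox{0.82\textwidth}{$\K(A(G_{n-1}-G_n))$ is within $e^{-r/2}$ of an operator supported in $B_r(0)$ whenever $r\geq L_n^{21(d+1)}$.}
\end{equation}
Together with Lemma \ref{lem:G}, this shows that $\varphi^{\rm esc}$ is rapid.

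Finally, $U(t)\varphi^{\rm esc}$ is supported in $B_{Ct}(0)$ up to an error $O(t^{-\infty})$, also in $\cH^\Gamma$. So \eqref{eq:escape} holds in $\cH^\Gamma$ as well, the loss being a power of $t$. Consequently the inner product of $\cT^{-1}\tau^t\cT[\varphi^{\rm esc}]$ with any rapid vector is $O(t^{-\infty})$. The fractional part of a real $t$ can be moved to the other vector. The autocorrelation of $[\varphi^{\rm esc}]$ is thus integrable, and its spectral measure has a density.
\end{proof}

\begin{rem}[\textbf{Negative times}]\label{rem:reverse}
The evolution $U(-t)$ has the same structure, with the slots in reverse order, the gates inverted and $\mu$ replaced by $-\mu$. We never used the order of the three slots between two scrambles. All statements above therefore hold for negative times.
\end{rem}

\subsection{An equation at the edge of a vacant cone}

Let $\Pi_x$ be the projection onto the vectors vacant on $x+2e_d+\cK_0$. We take $x=-2e_d$ for the moment. Then this cone is $\cK_0$, and the probes of $x$ sit at $y=6e_d$. Fix $(i,\alpha)$, and write $W=W^\alpha_{x,x+e_i}$ and $\gamma=\gamma_y^{i,\alpha}$. For $a=\Pi_xa$ we define
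\[
\varphi^\pm_a:=\gamma(\theta_y)\,a\mp\ii\mu'[W,a],\qquad\mu':=\mu\int_0^1f(s)\,ds\asymp\mu^{3/2}.
\]
These vectors are vacant on $\cK_0\setminus\{y\}$. The second term compensates for the one process that prevents the first term from starting an avalanche.

\begin{lem}\label{lem:probe}
$\|\K(1-A)\varphi^+_a\|\leq C\mu^2\log(1/\mu)\|a\|$. The same holds for $\varphi_a^-$ at negative times.
\end{lem}

\begin{proof}
Let $\|a\|=1$. The operator $\K(1-A)$ is a product of at most $C$ factors $U(t)^{-1}E_z(t)U(t)$ with $t\leq2\ell$. To first order in the perturbation, each factor involves only the terms $V_{x'}$ in its ideal light cone. At a cost $O(\mu^2)$, we may therefore drop all $V_{x'}$ outside a fixed ball, as well as all remainders $\mathcal R_{x'}$.

Let $\Theta$ be the resulting evolution up to time $2\ell$, with the projections of the monomial $1-A$ inserted. Let $\Theta_0$ be its ideal version. By Duhamel's formula, $\Theta$ equals $\Theta_0$, plus $\ii\mu$ times a sum of time integrals with a single probe term inserted, plus $O(\mu^2)$. We apply this to $\gamma(\theta_y)a$.

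We use two consequences of the one-site expansion in Lemma \ref{lem:fault}. They hold up to $O(\varepsilon)$ at all sites not touched by the $W$-factor of the inserted term. Its $\gamma$-factor does not affect that expansion: on the range of $\mathsf R_z$ it is a phase-controlled operation on a probe mailbox.
\begin{itemize}
\item \emph{Transmission.} If the first site of a nearest-neighbor path in $\cK_0$ is lit by time $t_0$, the $k$-th next site is lit by time $t_0+k$. Indeed, any other history contains an event (F2) on the path.
\item \emph{Ignition.} While a site stays dormant, each of its probe lines evolves autonomously by swaps and projections, by \eqref{eq:dormant}. Any traceless operator on the line is then annihilated within two cycles.
\end{itemize}
Consider the three vertical columns starting at $y$ and $y\pm e_1$. They all lead to $B_1(\ell e_d)$. In the ideal term, $y$ is lit at time $1$ by ignition. By transmission, $\Theta_0\gamma(\theta_y)a=O(\varepsilon)$.

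Now insert at time $s$ a probe term other than the one labelled $(x,i,\alpha)$. Its $W$-factor acts on a pair of sites, which meets at most two columns. There are three cases.
\begin{enumerate}
\item The pair does not contain $y$. Then $y$ is lit at time $1$, and we use a column that avoids the pair.
\item The pair contains $y$ and $s>3$. Then both sites $y\pm e_1$ are lit by time $2$, and one of their columns avoids the pair.
\item The pair contains $y$ and $s\leq3$. Then the inserted $\gamma$-factor ignites its own site by time $4$. That site is above the pair, and we use the column that starts there.
\end{enumerate}
In each case the contribution is $O(\varepsilon)$.

It remains to insert the term $(x,i,\alpha)$ itself. By transmission, we may assume that $y$ is dormant at times $1$ and $2$. By ignition, we may assume $s\leq1$. Fix the phase $\theta$ of $y$.

Up to time $s$, the probe line evolves by maps commuting with conjugation by $u\otimes u$ for all $u\in U(q)$. By Schur's lemma, the part of $\gamma(\theta)$ that remains on the mailbox alone is $b(s,\theta)\gamma(\theta)$, for a scalar with $|b(s,\theta)-1|\leq Cs$. The insertion multiplies the line by $\gamma(\theta+s)$, from the left or from the right. Afterwards only the trace survives, and on both sides it equals $b(s,\theta)f(s)$. On the other registers, the insertion thus reduces to $\ad W$ at time $s$. Moving it to time $0$ costs $Cs$.

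We sum over the orthogonal phase sectors and use transmission once more to remove the condition on $y$. This gives
\[
\Theta\,\gamma(\theta_y)a=\ii\mu'\,\Theta_0[W,a]+O\Big(\mu\int_0^1sf(s)\,ds+\mu^2+\varepsilon\Big).
\]
The integral is at most $CJ^{-2}\log J$, and $\|\Theta-\Theta_0\|\leq C\mu$. This proves the first claim. The second follows from Remark \ref{rem:reverse}, since $f$ is even.
\end{proof}

On the tensor factor of $B_r(x)$, let $Q_{x,r}$ be the projection onto the orthogonal complement of $\Omega$ and $\sum_{z\in B_r(x)}\hat h_z$. Put $\Xi(r):=\exp(\log^3(2+r))$. Local operators act on a family $\psi\in\cH^\Gamma$ component by component.

\begin{prop}[\textbf{Edge equation}]\label{prop:edge}
Let $\Gamma\in\{\{0\},\Gamma_0\}$, and let $\psi$ belong to the singular subspace of $\cT^{-1}\tau^t\cT$ in $\cH^\Gamma$. For all $x,i,\alpha$ there are operators $D_r$ supported in $B_r(x)$ such that
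\[
\Pi_x\ad(W^\alpha_{x,x+e_i})\psi=\sum_{r\geq1}\Pi_xD_rQ_{x,r}\psi,\qquad\|D_r\|\leq C\mu^{1/4}\,\Xi(r)^{-1/2}.
\]
The series converges in each component.
\end{prop}

\begin{proof}
Our estimates do not depend on the choice of origin, so we keep $x=-2e_d$. For local $a=\Pi_xa$,
\[
(\varphi_a^+)^{\rm esc}=\varphi_a^+-\K(1-A)\varphi_a^+-\sum_{n\geq n_0}\K\big(A(G_{n-1}-G_n)\big)\varphi_a^+ .
\]
We subtract this from the corresponding identity for $\varphi_a^-$ and divide by $2\ii\mu'$. The term $\gamma(\theta_y)a$ cancels. The result has the form $[W,a]-\cG a$, with a linear operator $\cG$. By Proposition \ref{prop:escape}, it is orthogonal to $\psi$, to $\Omega$, and to the invariant vector $\mathbf h\in\cH^{\Gamma_0}$.

We approximate $\cG$ by operators $\cG_r$ supported in $B_r(x)$. For the term of index $n$, we use \eqref{eq:local} if $r\geq2L_n^{21(d+1)}+20\log(1/\mu)$. For smaller $r$ we replace the term by zero and use Lemma \ref{lem:G}. We treat $\K(1-A)$ in the same way, with threshold $C+20\log(1/\mu)$ and Lemma \ref{lem:probe}.

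Recall that $\log L_n\leq C(n+1)^2$ and $\mu'\geq c\mu^{3/2}$. Moreover, $\Xi(C\log(1/\mu))$ grows more slowly than any power of $1/\mu$. Hence $\cG_0=0$ and
\begin{equation}\label{eq:Gr}
\|(\cG-\cG_r)\Pi_x\|\leq C\mu^{1/4}/\Xi(r).
\end{equation}

Let $\Pi^r$ impose the vacancy condition of $\Pi_x$ only inside $B_r(x)$. Since $\ad W$ annihilates $\Omega$ and $\mathbf h$, the vector $\cG a$ is orthogonal to both. For $a$ supported in $B_r(x)$, we write $\cG_ra=\cG a-\sum_{j>r}(\cG_j-\cG_{j-1})a$. The restriction of $\mathbf h$ to $B_j(x)$ has norm $|B_j|^{1/2}$. So \eqref{eq:Gr} gives
\[
\|\Pi^r\cG_r^*(1-Q_{x,r})\|\leq C\mu^{1/4}\,\Xi(r)^{-1/2}.
\]
Put $D_r:=\Pi^r(\cG_r^*Q_{x,r}-\cG_{r-1}^*Q_{x,r-1})$. It has the stated norm, and $D_r=D_rQ_{x,r}$ because $Q_{x,r-1}(1-Q_{x,r})=0$. For every local $a=\Pi_xa$,
\[
\langle[W,a],\psi\rangle=\lim_{r\to\infty}\langle Q_{x,r}\cG_ra,\psi\rangle=\sum_r\langle D_r^*a,\psi\rangle .
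\]
This is the claimed identity.
\end{proof}

\subsection{A Hardy inequality}

The left side of the edge equation sees only the edge of a vacant cone, while the right side sees everything in a ball. We now construct weights for which the first controls the second. This is where we use $d\geq3$.

For a finite set $X$ and a site $y$, let $k(y,X)$ be the Lebesgue measure of
\[
\bigcup_{x\in X\setminus\{y\}}\big[\log_2|x-y|-1,\ \log_2|x-y|+1\big].
\]
It counts the scales at which $X$ is visible from $y$. Let $k_\rho(y,X)$ be the measure of the part of this set above $\log_2\rho$. We also measure how deeply $y$ is buried under $X$:
\begin{align*}
s_j(y,X)&:=\max_{x\in X}\big((x-y)_d-(1+2^{-j})|(x-y)_\perp|\big)_+,\\
b(y,X)&:=\sum_{j\geq0}(j+1)\min\big(1,2^{-j}s_j(y,X)\big),
\end{align*}
with $s_j(y,\emptyset)=0$. The weight is
\[
w(y,X):=2^{-2d\,k(y,X)-14d\,b(y,X)} .
\]
We call $z\in X$ \emph{exposed} if $X\cap(z+\cK_0)=\{z\}$.

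\begin{lem}\label{lem:weights}
The weights have the following properties.
\begin{enumerate}
\item[(a)] If $r\geq1$, $|y-y'|\leq r$ and $X\triangle X'\subseteq B_r(y)$, then
\[
|k_r(y,X)-k_r(y',X')|\leq C,\qquad w(y,X)\leq e^{C\log^2(2+r)}w(y',X').
\]
\item[(b)] $\sum_{y\in X}2^{-2d\,k(y,X)}\leq1$.
\item[(c)] For every $y\in X$ there is an exposed $z\in X$ with $w(y,X)\leq C(1+|z-y|)^{-5d}w(z,X)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Points within distance $4r$ of $y$ contribute at most $C$ to $k_r$. The interval of any other point $x$ moves by at most $Cr/|x-y|$. The components of the union have length at least $2$. Hence its measure in a unit window at height $u$ changes by at most $Cr2^{-u}$, which proves the first bound. For the second, note that $0\leq k-k_r\leq\log_2r+1$. Moreover, each $s_j$ changes by at most $Cr$, so $b$ changes by at most $C\log^2(2+r)$.

(b) We use induction on $|X|$. If $X$ has diameter $\Delta>0$, split it into at most $9^d$ pieces of diameter at most $\Delta/8$. Every $y\in X$ sees a point at distance at least $\Delta/2$. Hence $k(y,X)$ exceeds the value for its own piece by at least $2$. Since $9^d2^{-4d}\leq1$, the claim follows.

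(c) Let $j_0$ be the largest $j$ with $s_j(y,X)\geq2^j$, and $j_0:=0$ if there is none. Since $s_{j_0+1}(y,X)<2^{j_0+1}$, the set $X\cap(y+\cK_{j_0})$ lies within distance $C4^{j_0}$ of $y$. Let $z$ be a point of this set with maximal last coordinate.

Then $z$ is exposed, and $s_j(z,X)=0$ for $j\leq j_0$. For $j>j_0$ we have $s_j(z,X)\leq s_j(y,X)$, because $z-y\in\cK_j$. Hence $b(z,X)\leq b(y,X)-j_0$. On the other hand, $k(z,X)\leq k(y,X)+\log_2(1+|z-y|)+C$. These two bounds give (c).
\end{proof}

Let $\mathsf w_{x,r}$ multiply $\cH_X$ by $w(x,X\setminus B_r(x))^{1/2}$. It commutes with every operator supported in $B_r(x)$. For $\psi\in\cH^\Gamma$ we define
\[
\cD(\psi):=\sum_{x\in\Z^d/\Gamma}\ \sum_{i=1}^d\big\|\mathsf w_{x,1}\Pi_x(1-P_{x,i})\psi\big\|^2 ,
\]
where the norm is the $\ell^2$ sum over all components. The operator $1-P_{x,i}$ annihilates the vectors vacant at both $x$ and $x+e_i$. Hence parts (a) and (b) give $\cD(\psi)\leq C\|\psi\|^2<\infty$.

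\begin{prop}[\textbf{Hardy inequality}]\label{prop:hardy}
For all $r\geq1$,
\[
\sum_{x\in\Z^d/\Gamma}\|\mathsf w_{x,r}Q_{x,r}\psi\|^2\leq e^{C\log^2(2+r)}\,\cD(\psi).
\]
\end{prop}

\begin{proof}
\emph{Exposed points close to other points.} Let $\mathcal C_r$ be the sum of $w(z,X)\|\psi_X\|^2$ over $X$ modulo $\Gamma$ and over exposed $z\in X$ with $\dist(z,X\setminus\{z\})\leq r$. We claim that
\begin{equation}\label{eq:contact}
\mathcal C_r\leq Cr^{3d}\,\cD(\psi).
\end{equation}
Fix $Y\neq\emptyset$ and put $g(z):=\psi_{Y\cup\{z\}}$ for $z\notin Y$. Identifying the one-site spaces, we view $g$ as a function with values in a fixed Hilbert space. It vanishes at infinity.

The range of $P$ is symmetric under exchange of the two sites, and $w$ increases when points are removed. Therefore
\begin{equation}\label{eq:grad}
\cD(\psi)\geq\frac12\sum_{Y\bmod\Gamma}\ \sum_{x,i}w(x,Y)\|g(x+e_i)-g(x)\|^2 .
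\end{equation}
The inner sum runs over the edges for which $Y$ avoids $x$, $x+e_i$ and $x+2e_d+\cK_0$.

Suppose that $Y$ avoids $z+\cK_0$, and let $\cK':=\{v\mid v_d\geq4|v_\perp|\}$. Average over lattice paths from $z$ to infinity in $z+\cK'$ that stay within bounded distance of straight rays. This gives a unit flow of size at most $C(1+|x-z|)^{1-d}$. Since $\sum_nn^{3/2-d}<\infty$ for $d\geq3$, the Cauchy--Schwarz inequality yields
\[
\|g(z)\|^2\leq C\sum_{x,\,x+e_i\in z+\cK'}(1+|x-z|)^{-1/2}\|g(x+e_i)-g(x)\|^2 .
\]
All these edges occur in \eqref{eq:grad}. To prove \eqref{eq:contact}, it is thus enough to show, for each $x$ and each dyadic $\rho$, that
\[
\sum_zw(z,Y)\leq Cr^{3d}w(x,Y).
\]
Here the sum runs over the $z$ as above with $\dist(z,Y)\leq r$, $x\in z+\cK'$ and $\rho\leq1+|x-z|<2\rho$.

For such $z$ we have $b(z,Y)\geq b(x,Y)$. Also $\dist(x,Y)\geq c\rho$, so $k(x,Y)\leq k_\rho(x,Y)+C$. If $\rho<r$, there are at most $Cr^d$ terms, and each is at most $Cw(x,Y)$ by Lemma \ref{lem:weights}(a).

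If $\rho\geq r$, put $Y':=Y\cap B_{4\rho}(x)$ and choose $z'\in Y'$ with $|z'-z|\leq r$. Then
\begin{align*}
k(z,Y)&\geq k(z',Y')+k_{16\rho}(z',Y)-\log_2r-C\\
&\geq k(z',Y')+k(x,Y)-\log_2r-C .
\end{align*}
Each $z'$ is used at most $Cr^d$ times. Lemma \ref{lem:weights}(b), applied to $Y'$, completes the proof of \eqref{eq:contact}.

\emph{All points.} Let $\mathcal C'_r$ be the sum of $w(y,X)\|\psi_X\|^2$ over $X$ modulo $\Gamma$ and over the $y\in X$ that are not exposed or satisfy $\dist(y,X\setminus\{y\})\leq r$. If $y$ is not exposed, the point $z$ of Lemma \ref{lem:weights}(c) differs from $y$. Hence
\[
\mathcal C'_r\leq\mathcal C_r+C\sum_{\rho\geq1}\rho^{d-1}\rho^{-5d}\,\mathcal C_\rho\leq Cr^{3d}\,\cD(\psi).
\]
If $x+2e_d+\cK_0$ contains an occupied site, neither $x$ nor $x+e_i$ can be exposed. Therefore
\begin{equation}\label{eq:full}
\sum_{x,i}\|\mathsf w_{x,1}(1-P_{x,i})\psi\|^2\leq\cD(\psi)+C\mathcal C'_1\leq C\cD(\psi).
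\end{equation}

\emph{One ball.} Let $\xi$ be a vector on $B_r(x)$. Let $\xi_1$ and $\xi_{\geq2}$ be its parts with exactly one and with at least two occupied sites. By \eqref{eq:linear} and the discrete Poincar\'e inequality, $\|Q_{x,r}\xi_1\|^2\leq Cr^C\sum\|(1-P)\xi_1\|^2$, where the sum runs over the edges of the ball. Consequently
\[
\|Q_{x,r}\xi\|^2\leq Cr^C\Big(\|\xi_{\geq2}\|^2+\sum\|(1-P)\xi\|^2\Big).
\]
We apply this to $\mathsf w_{x,r}\psi$, for each configuration outside the ball, and sum over $x$. By Lemma \ref{lem:weights}(a), the two terms on the right are bounded by $e^{C\log^2(2+r)}$ times $\mathcal C'_{2r}$ and the left side of \eqref{eq:full}, respectively.
\end{proof}

\subsection{Absence of singular spectrum}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Gamma\in\{\{0\},\Gamma_0\}$, and let $\psi$ be in the singular subspace of $\cT^{-1}\tau^t\cT$ in $\cH^\Gamma$. The operator $\mathsf w_{x,1}\Pi_x$ commutes with all operators on $\{x,x+e_i\}$. We use \eqref{eq:gap}, then Proposition \ref{prop:edge} with Lemma \ref{lem:weights}(a) and Minkowski's inequality, and finally Proposition \ref{prop:hardy}:
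\begin{align*}
\cD(\psi)^{1/2}&\leq C\Big(\sum_{x,i,\alpha}\big\|\mathsf w_{x,1}\Pi_x\ad(W^\alpha_{x,x+e_i})\psi\big\|^2\Big)^{1/2}\\
&\leq C\mu^{1/4}\sum_{r\geq1}\frac{e^{C\log^2(2+r)}}{\Xi(r)^{1/2}}\Big(\sum_x\|\mathsf w_{x,r}Q_{x,r}\psi\|^2\Big)^{1/2}\leq C\mu^{1/4}\,\cD(\psi)^{1/2}.
\end{align*}
The constant does not depend on $\mu$, and $\cD(\psi)$ is finite. For small $\mu$ we conclude that $\cD(\psi)=0$.

By Proposition \ref{prop:hardy}, $Q_{x,r}\psi=0$ for all $x$ and $r$. Hence $\psi$ is a multiple of $\mathbf h$. For $\Gamma=\{0\}$, square summability forces $\psi=0$, which proves (i). For $\Gamma=\Gamma_0$, the singular subspace of $\tau^t$ is $\C\cT\mathbf h=\C H$. Up to a rescaling of the norm, $\cH^{\Z^d}$ is an invariant subspace of $\cH^{\Gamma_0}$. This proves (ii). Mixing follows from the Riemann--Lebesgue lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:approach}]
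Write $\sigma=\sigma(\omega)$. The states $\omega_+$ and $\omega_{\rm eq}$ are stationary, have the specific energy of $\omega$, and have specific entropy at least $s(\omega)$; see \cite{JPT,JPS}. We may assume $a=a^*$. After subtracting a multiple of the energy density, we may also assume $[a]\perp H$ in $\cH^{\Z^d}$.

Let $\eta>0$. By part (ii), the time average $a_T:=T^{-1}\int_0^T\tau^t(a)\,dt$ satisfies $\|[a_T]\|<\eta$ for large $T$. We have
\[
a_T=a+\ii[H,b_T],\qquad b_T:=\int_0^T(1-t/T)\,\tau^t(a)\,dt .
\]
Truncating $b_T$ by the Lieb--Robinson bounds, we find a local $b=b^*$ such that $g:=a+\ii[H,b]$ satisfies $\|[g]\|\leq\eta$.

The pressure of $\lambda g$ is analytic near $\lambda=0$, with second derivative $\|[g]\|^2$. The Gibbs variational principle \cite[Section 6.2]{BR} then gives, for $\nu\in\{\omega_+,\omega_{\rm eq}\}$ and small $|\lambda|$,
\[
\lambda\,\nu(g-\tr g)\leq\sigma+\tfrac12\lambda^2\eta^2+C_g|\lambda|^3 .
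\]
Taking $\lambda=\pm\sqrt\sigma/\eta$ and using stationarity, we obtain
\[
|\omega_+(a)-\omega_{\rm eq}(a)|=|\omega_+(g)-\omega_{\rm eq}(g)|\leq3\eta\sqrt\sigma+2C_g\sigma/\eta^2 .
\]
Since $\eta$ was arbitrary, the claim follows.
\end{proof}

\begin{rem}[\textbf{Quasi-local conserved quantities}]
Every translation-invariant interaction $\Psi$ with $\sum_{X\ni0}\|\Psi(X)\|<\infty$ defines a vector of $\cH^{\Z^d}$. If its formal Hamiltonian is conserved by some $\Phi\in\mathcal U$, it is therefore a multiple of $H$, up to an additive constant. Part (ii) also identifies the hydrodynamic projection, with no time average: for local $a$ and $b$,
\[
\lim_{|t|\to\infty}\langle[a],\tau^t[b]\rangle=\frac{\langle[a],H\rangle\langle H,[b]\rangle}{\|H\|^2}.
\]
\end{rem}

\begin{rem}[\textbf{Scope of the method}]
The dimension $D$ is enormous and the set $\mathcal U$ is very small. The proof says nothing about familiar models such as the Heisenberg magnet, and it gives no rate of decay for general observables. It is restricted to infinite temperature, and the Hardy inequality used here fails for $d=2$. For translation-invariant initial states we obtain approach to equilibrium only to leading order. Whether $\omega_+=\omega_{\rm eq}$ holds exactly for an open set of initial Gibbs states is not settled by our argument.
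\end{rem}

\begin{thebibliography}{HKTP74}

\bibitem[AGP06]{AGP} P. Aliferis, D. Gottesman and J. Preskill, Quantum accuracy threshold for concatenated distance-3 codes, \emph{Quantum Inf. Comput.} 6 (2006), 97--165.

\bibitem[Amp26]{Ampelogiannis} D. Ampelogiannis, Application of the theory of C*-algebras to the emergence of hydrodynamics in quantum many-body systems, arXiv:2601.08601.

\bibitem[AD21]{AD} D. Ampelogiannis and B. Doyon, Long-time dynamics in quantum spin lattices: ergodicity and hydrodynamic projections at all frequencies and wavelengths, arXiv:2112.12747.

\bibitem[AB83]{ArakiBarouch} H. Araki and E. Barouch, On the dynamics and ergodic properties of the XY model, \emph{J. Stat. Phys.} 31 (1983), 327--345.

\bibitem[BKP19]{BKP} B. Bertini, P. Kos and T. Prosen, Exact correlation functions for dual-unitary lattice models in $1+1$ dimensions, \emph{Phys. Rev. Lett.} 123 (2019), 210601.

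\bibitem[Bou15]{Bouch} G. Bouch, Complex-time singularity and locality estimates for quantum lattice systems, \emph{J. Math. Phys.} 56 (2015), 123303.

\bibitem[BR97]{BR} O. Bratteli and D. W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed., Springer, 1997.

\bibitem[Doy22]{Doyon} B. Doyon, Hydrodynamic projections and the emergence of linearised Euler equations in one-dimensional isolated systems, \emph{Commun. Math. Phys.} 391 (2022), 293--356.

\bibitem[G\'ac01]{Gacs} P. G\'acs, Reliable cellular automata with self-organization, \emph{J. Stat. Phys.} 103 (2001), 45--267.

\bibitem[HKTP74]{HKTP} R. Haag, D. Kastler and E. B. Trych-Pohlmeyer, Stability and equilibrium states, \emph{Commun. Math. Phys.} 38 (1974), 173--193.

\bibitem[Has07]{Hastings} M. B. Hastings, Random unitaries give quantum expanders, \emph{Phys. Rev. A} 76 (2007), 032315.

\bibitem[Hop39]{Hopf} E. Hopf, Statistik der geod\"atischen Linien in Mannigfaltigkeiten negativer Kr\"ummung, \emph{Ber. Verh. S\"achs. Akad. Wiss. Leipzig} 91 (1939), 261--304.

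\bibitem[JPS26]{JPS} V. Jak\v{s}i\'c, C.-A. Pillet and A. Szczepanek, Approach to equilibrium in translation-invariant quantum systems: Structural results II, arXiv:2610.21475.

\bibitem[JPT24]{JPT} V. Jak\v{s}i\'c, C.-A. Pillet and C. Tauber, Approach to equilibrium in translation-invariant quantum systems: Some structural results, \emph{Ann. Henri Poincar\'e} 25 (2024), 715--749.

\bibitem[LaR72]{LanfordRobinson} O. E. Lanford and D. W. Robinson, Approach to equilibrium of free quantum systems, \emph{Commun. Math. Phys.} 24 (1972), 193--210.

\bibitem[LiR72]{LR} E. H. Lieb and D. W. Robinson, The finite group velocity of quantum spin systems, \emph{Commun. Math. Phys.} 28 (1972), 251--257.

\bibitem[Lin97]{Lin} H. Lin, Almost commuting selfadjoint matrices and applications, \emph{Fields Inst. Commun.} 13 (1997), 193--233.

\bibitem[NSY19]{NSY} B. Nachtergaele, R. Sims and A. Young, Quasi-locality bounds for quantum lattice systems I, \emph{J. Math. Phys.} 60 (2019), 061101.

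\bibitem[NVH18]{NVH} A. Nahum, S. Vijay and J. Haah, Operator spreading in random unitary circuits, \emph{Phys. Rev. X} 8 (2018), 021014.

\bibitem[Pet26]{Pettinari} L. Pettinari, A finite-range, translation-invariant counterexample to Weak Gibbsianity, arXiv preprint, October 2026.

\bibitem[Pis14]{Pisier} G. Pisier, Quantum expanders and geometry of operator spaces, \emph{J. Eur. Math. Soc.} 16 (2014), 1183--1219.

\bibitem[Pro99]{Prosen} T. Prosen, Ergodic properties of a generic nonintegrable quantum many-body system in the thermodynamic limit, \emph{Phys. Rev. E} 60 (1999), 3949.

\bibitem[Rob73]{Robinson} D. W. Robinson, Return to equilibrium, \emph{Commun. Math. Phys.} 31 (1973), 171--189.

\bibitem[Shi19]{Shiraishi} N. Shiraishi, Proof of the absence of local conserved quantities in the XYZ chain with a magnetic field, \emph{EPL} 128 (2019), 17002.

\bibitem[ST26]{ShiraishiTasaki} N. Shiraishi and H. Tasaki, The $S=\frac12$ XY and XYZ models on the two- or higher-dimensional hypercubic lattice do not possess nontrivial local conserved quantities, \emph{Ann. Henri Poincar\'e} (2026), arXiv:2412.18504.

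\bibitem[SS19]{SS} V. Sidoravicius and A. Stauffer, Multi-particle diffusion limited aggregation, \emph{Invent. Math.} 218 (2019), 491--571.

\bibitem[TB05]{TB} B. M. Terhal and G. Burkard, Fault-tolerant quantum computation for local non-Markovian noise, \emph{Phys. Rev. A} 71 (2005), 012336.

\bibitem[Wes26]{Wesle} M. Wesle, A counterexample to the weak Gibbs and regularity conjectures, arXiv:2611.06617.

\end{thebibliography}

\end{document}
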